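\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{complem}[thm]{Complement}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{say}[thm]{}
\newtheorem{notation}[thm]{Notation}
\newtheorem{comments}[thm]{Comments}

\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathcal F}
\newcommand{\CC}{\mathbb C}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\lap}{\partial_z\partial_{\bar z}}

\begin{document}

\title[Pluricanonical direct images]{Pluricanonical direct images along a normal crossing discriminant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a projective morphism $f:X\to Y$ of smooth complex varieties whose discriminant divisor has simple normal crossings and which is semi-stable in codimension 1. We show that $f_*\omega_{X/Y}^m$ is locally free for every $m\geq 1$. If $Y$ is projective, it is nef and satisfies Koll\'ar vanishing. The base is not modified and the fibers are arbitrary. We also show that every good relative minimal model of $f$ is flat with semi-log-canonical fibers.
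\end{abstract}

\maketitle

Let $f:X\to Y$ be a surjective morphism of smooth projective varieties that is smooth outside a simple normal crossing (snc) divisor $D\subset Y$. By Hodge theory, $f_*\omega_{X/Y}$ is locally free \cite{Kol86b, Nak86}, satisfies a vanishing theorem \cite{Kol86a}, and is nef if the local monodromies are unipotent \cite{Fuj78, Kaw81}. One would like to have the same results for the sheaves $f_*\omega_{X/Y}^m$.

For $m\geq 2$ these sheaves are nef over curves \cite{Kaw82}. Over any base they are weakly positive \cite{Vie83} and carry positively curved singular metrics \cite{BP08, PT18}. This leaves open what happens where the components of $D$ meet. Fujino \cite{Fuj16} conjectured that they become locally free and nef after some generically finite base change. He proved this when the generic fiber has a good minimal model, and Takayama \cite{Tak16} described the metrics in that case. Their base change comes from weak semi-stable reduction \cite{AK00}. It involves blow-ups that cannot be read off from $D$.

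There are two classical cases in which no blow-up is needed. For families of curves this follows from the extension theorems of Moret-Bailly \cite{MB85} and de~Jong--Oort \cite{dJO97}. For fibers with torsion canonical class it is the descent of the moduli part in the canonical bundle formula \cite{Kaw98, Amb04}.

We show that blow-ups are never needed. The main step is a maximum principle for the $L^{2/m}$-norm of a pluricanonical form over a punctured disc. Its constant depends only on the dimension of the fibers, so it can be applied to one coordinate of the base at a time.

\medskip
All varieties are over $\CC$.

\begin{notation}[Normal crossing discriminant]\label{setup}
Let $f:X\to Y$ be a projective, surjective morphism with connected fibers between smooth, quasi-projective varieties. Set $d:=\dim Y$ and $n:=\dim X-d$. We assume that $f$ is smooth over
$$
Y^\circ:=Y\setminus (D\cup T),
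$$
where $D$ is an snc divisor and $T$ is closed of codimension $\geq 2$. We also assume that $E:=\red f^*D$ is snc. This can be arranged by blowing up $X$ over $D$, which does not change $f_*\omega^m_{X/Y}$. Local coordinates $t_1,\dots,t_d$ on $Y$ are called {\it adapted} if $D=(t_1\cdots t_k=0)$ for some $k\geq 0$.

We call $f$ {\it locally stable in codimension 1} if, for every generic point $\eta$ of $D$, the generic fiber of $f$ has a proper, normal model over $\OO_{Y,\eta}$ that forms a log canonical pair with its scheme-theoretic special fiber. This holds if $f$ is semi-stable in codimension 1, that is, if $f^*D$ is reduced over the generic points of $D$.

An $m$-canonical form $s=g\cdot (dx_1\wedge\dots\wedge dx_n)^m$ defines a measure $|s|^{2/m}:=|g|^{2/m}\prod_j \sqrt{-1}\,dx_j\wedge d\bar x_j$. For a section $s$ of $\omega_{X/Y}^m$ and $y\in Y^\circ$ we set
$$
V_s(y):=\int_{X_y}|s|^{2/m}.
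$$
This is a continuous function of $y$.
\end{notation}

\begin{thm}[Locally stable case]\label{main.thm}
In the setting of Notation \ref{setup}, assume that $f$ is locally stable in codimension 1. Then, for every $m\geq 1$,
\begin{enumerate}
\item $f_*\omega_{X/Y}^m$ is locally free.
\end{enumerate}
If $Y$ is projective then, in addition,
\begin{enumerate}\setcounter{enumi}{1}
\item $H^i\bigl(Y,\omega_Y\otimes A\otimes f_*\omega^m_{X/Y}\bigr)=0$ for every $i>0$ and every ample line bundle $A$, and
\item $f_*\omega_{X/Y}^m$ is nef.
\end{enumerate}
\end{thm}

These bundles have the same kind of norm estimates and functoriality as the canonical extension of a Hodge bundle.

\begin{complem}\label{main.compl}
Under the same assumptions, let $s_1,\dots,s_N$ be a local basis of $f_*\omega^m_{X/Y}$ at $y$, and choose adapted coordinates centered at $y$. There is a $C>0$ such that
$$
C^{-1}|c|^{2/m}\leq V_{\sum c_is_i}(t)\leq C\,|c|^{2/m}\prod_{i=1}^k\bigl|\log|t_i|\bigr|^n
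\eqno{(\ref{main.compl}.1)}
$$
for all $c\in\CC^N$ and all $t\in Y^\circ$ near $y$.
\end{complem}

If $f$ is not locally stable in codimension 1, the sheaf to consider is
$$
\FF_m(f):=f_*\bigl(\omega_X(E)^{\otimes m}\bigr)\otimes\omega_Y(D)^{\otimes -m}\subset f_*\omega^m_{X/Y}.
$$

\begin{cor}[Logarithmic case]\label{log.cor}
Let $f$ be as in Notation \ref{setup} and $m\geq 1$.
\begin{enumerate}
\item $\FF_m(f)$ is locally free.
\item Assume that $f$ is locally stable in codimension 1. Let $f':X'\to Y'$ also be as in Notation \ref{setup}, and let $\tau:Y'\to Y$ be a morphism such that $Y'^\circ=\tau^{-1}(Y^\circ)$ and $f'$ is the pull-back of $f$ over $Y'^\circ$. Then $\FF_m(f')=\tau^*f_*\omega^m_{X/Y}$.
\end{enumerate}
\end{cor}

The same estimate controls minimal models. A morphism to a smooth variety is {\it locally stable} if it is flat, its relative canonical class is $\mathbb Q$-Cartier and its fibers are semi-log-canonical.

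\begin{thm}[Minimal models]\label{mm.thm}
In the setting of Notation \ref{setup}, assume that $f$ is locally stable in codimension 1. Let $p:W\to Y$ be a projective morphism such that $W$ is birational to $X$ over $Y$, has canonical singularities, and $K_W$ is $p$-semi-ample. Then $p$ is locally stable. In particular, it is flat.
\end{thm}

\begin{cor}[Finite base change]\label{cover.cor}
Let $f$ be as in Notation \ref{setup} and let $e$ be a common multiple of the multiplicities of $f^*D$. Let $\tau:Y'\to Y$ be finite and surjective. Assume that $Y'$ is smooth, $\red\tau^*D$ is snc and the ramification indices over $D$ are divisible by $e$.
\begin{enumerate}
\item Theorem \ref{main.thm} holds for every resolution $X'$ of the main component of $X\times_YY'$.
\item If $K_X$ is $f$-semi-ample over $Y^\circ$, then the pulled-back family over $\tau^{-1}(Y^\circ)$ extends to a projective, locally stable family over $Y'$ with relatively semi-ample canonical class.
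\end{enumerate}
\end{cor}

\begin{comments}
Covers as in Corollary \ref{cover.cor} exist by \cite[Thm.17]{Kaw81}. Applied to a log resolution of the discriminant, (\ref{cover.cor}.1) proves Fujino's conjecture. That conjecture also follows from \cite{Fuj16} and the recently announced abundance theorem \cite{OAI26}, but that argument gives no control over the base change. We do not use abundance.

A model $W$ as in Theorem \ref{mm.thm} exists whenever the very general fiber has a good minimal model \cite[Thm.2.12]{HX13}. For $d=1$ the extension statement (\ref{cover.cor}.2) is known, also for pairs and over formal or analytic bases \cite{HX13, KNX18}. We do not treat pairs here.

Taking $D=\emptyset$ gives a purity theorem: Theorems \ref{main.thm} and \ref{mm.thm} apply to every $f$ that is smooth outside a subset of codimension $\geq 2$ of $Y$.

The normal crossing assumption cannot be dropped. Let $S\to\mathbb P^1$ be an elliptic K3 surface with 24 nodal fibers, let $B\to\mathbb A^2$ be the blow-up of the origin, and set $X:=S\times_{\mathbb P^1}B$. Then $f:X\to \mathbb A^2$ is smooth outside 24 concurrent lines and has nodal fibers over their generic points. The canonical class of $X$ is the pull-back of minus the exceptional curve of $B$. Hence $f_*\omega_X^m$ is the $m$th power of the ideal of the origin. Moreover, $K_X$ is $f$-semi-ample but $f$ is not flat.
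\end{comments}

\section{A maximum principle over the punctured disc}

\begin{thm}\label{max.thm}
For every $n$ there is a constant $C_n$ with the following property. Let $f:X\to\{0<|t|<1\}$ be a smooth, projective family with connected fibers of dimension $n$, and let $s\in H^0(X,\omega_f^m)$. Assume that $V_s(t)$ grows at most like a power of $|\log|t||$ as $t\to 0$. Then
$$
V_s(t)\leq C_n\bigl|\log|t|\bigr|^n\cdot\sup_{e^{-3}<|u|<e^{-1}}V_s(u)
\qquad\text{for } 0<|t|\leq e^{-2}.
$$
\end{thm}

The proof uses the Higgs sheaves of Viehweg and Zuo \cite{VZ03}. Schwarz lemmas for iterated Kodaira--Spencer maps, in the spirit of Paragraph \ref{schwarz.say}, are familiar from work on the hyperbolicity of moduli spaces \cite{VZ03, TY15, DLSZ24}. Paragraph \ref{compare.say} is a maximum principle for a Toda system, a technique used for Higgs bundles in \cite{DL20}.

We may assume that $s\neq 0$. Set $z:=-\log t$ and $x:=\operatorname{Re}z$. The vector field $\partial_z=-t\partial_t$ is single valued. Fix $R>2$. Until the last step we work over the relatively compact annulus $B:=\{\frac12<x<R+2\}$.

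\begin{say}[The cyclic cover]\label{cover.say}
Set $L:=\omega_{X/B}$. Let $Z$ be a projective resolution of the hypersurface $(a^m=s)$ in the total space of $L$, with projection $g:Z\to X$. It may be disconnected. We regard $a$ as a section of $g^*L$. Its image under $g^*L\to\Omega^n_{Z/B}$ is a relative $n$-form $\sigma$ with $\sigma^m=g^*s$. Choose a finite set $\Sigma\subset B$ outside of which $Z\to B$ is smooth and $Z_t\to X_t$ is generically finite of degree $m$.

Let $\theta$ be the Higgs field of $H^n(Z_t,\CC)$ over $B\setminus\Sigma$, evaluated on $\partial_z$. Then
$$
e_p:=\theta^p\sigma\in H^{n-p,p}(Z_t)\qquad (0\leq p\leq n)
$$
are holomorphic sections of the Hodge bundles. Cup product with a relatively ample class kills $\sigma$ and commutes with $\theta$, so the $e_p$ are primitive. Let $h_p:=\|e_p\|^2$ be their Hodge norms and set $h_{n+1}:=0$. Note that $h_0=mV_s$.

By Griffiths' curvature formula \cite[Lem.7.18]{Sch73}, a holomorphic section $v$ of a Hodge bundle satisfies
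$$
\lap\log\|v\|^2\geq\frac{\|\theta^*v\|^2-\|\theta v\|^2}{\|v\|^2}
$$
away from its zeros. For $p\geq 1$ we have $h_p=\langle e_{p-1},\theta^*e_p\rangle$, hence $h_p^2\leq h_{p-1}\|\theta^*e_p\|^2$. Therefore, wherever $h_p>0$,
$$
\lap\log h_p\geq\frac{h_p}{h_{p-1}}-\frac{h_{p+1}}{h_p}.
\eqno{(\ref{cover.say}.1)}
$$
For $p=0$ the first term on the right is omitted.
\end{say}

We have no control over $\Sigma$. The next lemma, which uses that $f$ itself is smooth over $\Sigma$, allows us to ignore it.

\begin{lem}\label{bounded.lem}
The functions $h_p$ are bounded near every point $b\in \Sigma$.
\end{lem}

Proof. Set $G^p:=R^pf_*\bigl(\Omega^{n-p}_{X/B}\otimes L^{-1}\bigr)$, so that $G^0=\OO_B$. Tensor the exact sequences
$$
0\to f^*\Omega^1_B\otimes\Omega^{q-1}_{X/B}\to\Omega_X^q\to\Omega^q_{X/B}\to 0
$$
with $L^{-1}$. The connecting maps, evaluated on $\partial_z$, give homomorphisms $\kappa:G^p\to G^{p+1}$ over all of $B$. Over $B\setminus\Sigma$ the map $\eta\mapsto a\cdot g^*\eta$ sends these sequences to the untwisted ones on $Z$, whose connecting maps give $\theta$ up to sign. Hence $e_p$ is, up to sign, the image of $\kappa^p(1)$.

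Over a neighborhood of $b$, represent $\kappa^p(1)$ by a smooth, $\bar\partial$-closed $(0,p)$-form $\eta$ with values in $\Omega^{n-p}_{X/B}\otimes L^{-1}$. Then $\pm e_p(t)$ is the Dolbeault class of $a\cdot g^*(\eta|_{X_t})$.

Fix a smooth metric on $L$. Choose fiberwise positive curvature forms $\omega$ and $\omega_Z$ of relatively ample line bundles on $X$ and $Z$, and set $\omega':=g^*\omega+\omega_Z$. Since $\omega'\geq g^*\omega$ on $Z_t$, pulling back does not increase pointwise norms of forms. The harmonic representative has the smallest $L^2$-norm in its Dolbeault class. Thus
$$
h_p(t)\leq\sup_{X_t}\bigl(|s|_L^{2/m}\,|\eta|^2\bigr)\cdot\int_{Z_t}\frac{\omega'^n}{n!}.
$$
The first factor is bounded near $b$ and the second is constant. \qed

\begin{say}[A Schwarz lemma]\label{schwarz.say}
Set $r_p:=p+(p+1)+\dots+n$, $r_{n+1}:=0$ and $c_p:=r_1\cdots r_p$. We claim that if $z_0\notin \Sigma$ and the closed disc $|z-z_0|\leq 1$ lies in $B$, then
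$$
h_p(z_0)\leq 2^pc_p\cdot\sup_{|z-z_0|\leq 1}h_0.
\eqno{(\ref{schwarz.say}.1)}
$$
To see this, translate $z_0$ to $0$ and scale $s$ so that the supremum is $1$. Set
$$
\gamma:=\max_{1\leq p\leq n}(h_p/c_p)^{1/p}.
$$
We may assume that $\gamma(0)>0$. For $\delta>0$ consider
$$
\Phi:=\log\gamma+2\log(1-|z|^2)+\delta\sum_{b}\log\frac{|z-b|}{2},
$$
where $b$ runs through the points of $\Sigma$ in the closed disc. By Lemma \ref{bounded.lem}, $\Phi$ attains its maximum at an interior point $z_1\notin\Sigma$. Choose $p\geq 1$ such that $h_p=c_p\gamma^p$ at $z_1$. We have $h_j\leq c_j\gamma^j$ for all $j\geq 0$, so (\ref{cover.say}.1) gives
$$
\tfrac1p\lap\log h_p\geq\tfrac1p(r_p-r_{p+1})\gamma=\gamma\qquad\text{at } z_1.
$$
If we replace $\log\gamma$ by $\frac1p\log(h_p/c_p)$ in $\Phi$, we get a function that is smooth near $z_1$ and still has a maximum there. Hence $\gamma(z_1)\leq 2(1-|z_1|^2)^{-2}$, and so $\Phi\leq\log 2$ everywhere. Letting $\delta\to 0$ gives $\gamma(0)\leq 2$, as claimed.
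\end{say}

\begin{say}[Comparison with a maximal degeneration]\label{compare.say}
Define positive functions of $x$ by
$$
k_0:=x^n\qquad\text{and}\qquad\frac{k_p}{k_{p-1}}:=\frac{p(n+1-p)}{4x^2}\quad(1\leq p\leq n),
$$
and set $k_{n+1}:=0$. Each $k_p$ is a constant multiple of $x^{n-2p}$, so $\lap\log k_p=(2p-n)/(4x^2)$. Thus the $k_p$ satisfy (\ref{cover.say}.1) with equality. Set
$$
w:=\max_{0\leq p\leq n}\log(h_p/k_p).
$$
Suppose that $w$ is finite at a point and the maximum is attained at the index $p$. Then $h_{p+1}/h_p\leq k_{p+1}/k_p$ at that point, and $h_p/h_{p-1}\geq k_p/k_{p-1}$ if $p\geq 1$. Therefore
$$
\lap\log(h_p/k_p)\geq 0\qquad\text{at that point.}
\eqno{(\ref{compare.say}.1)}
$$

Let $M>0$ be the supremum of $h_0=mV_s$ on $1<x<3$. By (\ref{schwarz.say}.1) there is a constant $C_n$, depending only on $n$, such that $w\leq\log(C_nM)$ on the circle $x=2$, outside $\Sigma$. By (\ref{schwarz.say}.1) and the growth assumption, $w\leq O(\log R)$ on the circle $x=R$. So, given $\epsilon>0$, for all large $R$ we have
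$$
w\leq\log(C_nM)+\epsilon x
\eqno{(\ref{compare.say}.2)}
$$
on both circles. For $\delta>0$, the function
$$
w-\epsilon x+\delta\Bigl(x^2+\sum_{b\in\Sigma}\log|t-t(b)|\Bigr)
$$
tends to $-\infty$ at $\Sigma$ by Lemma \ref{bounded.lem}. It has no local maximum in $2<x<R$, by (\ref{compare.say}.1) and since $\lap x^2>0$. Letting $\delta\to 0$, we see that (\ref{compare.say}.2) holds on $\{2\leq x\leq R\}\setminus\Sigma$.

In particular $mV_s\leq C_nM\,x^ne^{\epsilon x}$ there, and by continuity also on $\Sigma$. Now let $R\to\infty$ and then $\epsilon\to 0$. This proves Theorem \ref{max.thm}. \qed
\end{say}

\section{Moderate pluricanonical forms}

\begin{defn}\label{mod.defn}
Let $P$ be a complex manifold, $D\subset P$ an snc divisor and $T\subset P$ a closed analytic subset of codimension $\geq 2$. Let $f$ be a smooth, projective family with connected fibers of dimension $n$ over $P^\circ:=P\setminus(D\cup T)$. A holomorphic section $s$ of $\omega_f^m$ is {\it moderate at} $y\in P$ if, in adapted coordinates centered at $y$, there is a $C>0$ such that
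$$
V_s\leq C\Bigl(1+\sum_{i=1}^k\bigl|\log|t_i|\bigr|\Bigr)^C
$$
at all points of $P^\circ$ near $y$. This is an open condition on $y$. We call $s$ {\it moderate} if it is moderate at every point of $P$. Since $V_{s+s'}\leq 2V_s+2V_{s'}$, the moderate sections form a sheaf of $\OO_P$-modules.
\end{defn}

\begin{prop}\label{hartogs.prop}
If $s$ is moderate at the points of a dense subset of $D$, then $s$ is moderate. More precisely, $V_s\leq C\prod_{i=1}^k|\log|t_i||^n$ near every $y\in P$.
\end{prop}

Proof. Write $\Lambda:=\{e^{-3}<|u|<e^{-1}\}$. Since $T$ has codimension $\geq 2$, in any chart almost all lines parallel to a given coordinate axis miss $T$.

First let $y\in T\setminus D$. Choose a unit polydisc, disjoint from $D$, in which $y=(e^{-4},0,\dots,0)$ and the $t_1$-axis meets $T$ only at $y$. Then $V_s$ is bounded on a neighborhood of $\bar\Lambda\times\{0\}$. Apply Theorem \ref{max.thm} to the nearby parallel discs that miss $T$. It gives a uniform bound for $V_s$ on a dense subset of a neighborhood of $y$. By continuity, $V_s$ is bounded near $y$. Thus $V_s$ is locally bounded on $P\setminus D$.

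Next let $y\in D$ be the center of a unit polydisc in adapted coordinates. For $0\leq j\leq k$ let $P_j\subset P^\circ$ be the open set given by
$$
t_i\in\Lambda\ \ (i\leq j),\qquad |t_i|<e^{-2}\ \ (i>j),
$$
and let $K_j$ be the supremum of $V_s/\prod_{i=1}^k|\log|t_i||^n$ on $P_j$. The set $P_k$ is relatively compact in $P\setminus D$, so $K_k<\infty$.

For a dense set of points of $P_{j-1}$, the disc through the point in the $t_j$-direction misses $T$ and meets $D$ at a point where $s$ is moderate. Theorem \ref{max.thm} applies to these discs. By continuity we get $K_{j-1}\leq 3^nC_nK_j$. Hence $K_0<\infty$. \qed

\medskip
We return to Notation \ref{setup}. Coherent sheaves are identified with their analytifications. In adapted coordinates we write $dt:=dt_1\wedge\dots\wedge dt_d$.

\begin{lem}\label{order.lem}
Let $P\subset Y$ be an open set with adapted coordinates and let $s$ be a moderate section over $P$. Then the $m$-canonical form $S:=s\otimes f^*(dt)^m$ is meromorphic along every prime divisor $F$ over $X$ whose image meets $P$, and
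$$
\ord_FS\geq m\bigl(\ord_F(t_1\cdots t_d)-1\bigr).
$$
\end{lem}

Proof. For every $\epsilon>0$ the function $V_s\cdot|t_1\cdots t_d|^{2\epsilon-2}$ is locally integrable on $P$. By Fubini, the measure $|S|^{2/m}|t_1\cdots t_d|^{2\epsilon-2}$ is locally finite over $P$, on any smooth model $X_1\to X$ that contains $F$.

At a general point of $F$ over $P$, choose coordinates such that $F=(x_1=0)$. Write $S=g\cdot(dx)^m$ and $a:=\ord_F(t_1\cdots t_d)$. Then $g$ is holomorphic outside $F$ and $|g|^{2/m}|x_1|^{a(2\epsilon-2)}$ is integrable. By the sub-mean value inequality $g$ has polynomial growth, so it is meromorphic. Integrability now gives $\frac1m\ord_Fg+a(\epsilon-1)>-1$. Let $\epsilon\to 0$. \qed

\begin{prop}\label{ident.prop}
$\FF_m(f)$ is the sheaf of moderate sections. If $f$ is locally stable in codimension 1, then $\FF_m(f)=f_*\omega^m_{X/Y}$.
\end{prop}

Proof. Let $s$ be moderate and let $F\subset X$ be a prime divisor lying over $D\cup T$. If $F\subset E$, Lemma \ref{order.lem} shows that $S/(t_1\cdots t_k)^m$ has a pole of order at most $m$ along $F$. Otherwise, at a general point of $f(F)$, we can choose the coordinates such that $t_1$ vanishes on $f(F)$. Then the lemma shows that $S$ is regular along $F$. So $s$ is a section of $\FF_m(f)$.

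Conversely, let $y$ be a general point of $D$. Near $y$ all strata of $E$ are smooth over $D=(t_1=0)$. So at every point of $X_y$ there are coordinates $x_1,\dots,x_{n+1},t_2,\dots,t_d$ with $t_1=x_1^{a_1}\cdots x_r^{a_r}$. A local generator of $\omega_X(E)\otimes f^*\omega_Y(D)^{-1}$ restricts on the nearby fibers to
$$
\frac{dx_2}{x_2}\wedge\dots\wedge\frac{dx_r}{x_r}\wedge dx_{r+1}\wedge\dots\wedge dx_{n+1}.
$$
The corresponding measure has mass $O\bigl(|\log|t_1||^{r-1}\bigr)$ in the chart. Hence every section of $\FF_m(f)$ is moderate at $y$, and so everywhere by Proposition \ref{hartogs.prop}.

Finally, assume that $f$ is locally stable in codimension 1. Let $\eta$ be the generic point of $(t_1=0)\subset D$ and let $X_1$ be a model over $\OO_{Y,\eta}$ as in Notation \ref{setup}. If $s$ is an algebraic local section of $f_*\omega^m_{X/Y}$, then $S$ is regular on $X$, hence on the smooth locus of $X_1$. Since $\bigl(X_1,(t_1=0)\bigr)$ is log canonical, $S/t_1^m$ has a pole of order at most $m$ along every divisor over $X_1$. Thus $s\in\FF_m(f)_\eta$, and $s$ is moderate at the general points of $D$. By Proposition \ref{hartogs.prop} it is moderate. \qed

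\section{Local freeness and positivity}

Fix $m$ and let $N$ be the $m$th plurigenus of a general fiber. We may assume that $N>0$. By Siu's invariance of plurigenera \cite{Siu02}, over $Y^\circ$ the sheaf $f_*\omega^m_{X/Y}$ is locally free of rank $N$ and commutes with base change.

\begin{say}[Three analytic tools]\label{tools.say}
We use the following results.

\medskip
(\ref{tools.say}.1) By \cite{BP08}, see also \cite[Thm.4.2.2]{PT18}, $\omega_{X/Y}$ has a singular metric $e^{-\varphi}$ whose local weights are plurisubharmonic on all of $X$, such that on a general fiber $e^\varphi=\sup_u|u|^{2/m}/V_u$. Here $u$ runs through the nonzero $m$-canonical forms on the fiber.

\medskip
(\ref{tools.say}.2) The Ohsawa--Takegoshi theorem \cite{OT87}, \cite[Thm.4.1]{Dem00}. Let $\Omega$ be a Stein manifold and $M$ a line bundle with a singular metric whose weights are plurisubharmonic. Let $\ell:\Omega\to\CC^c$ be a bounded holomorphic submersion. Then every $M$-valued holomorphic top form $u$ of finite $L^2$-norm on $\ell^{-1}(0)$ extends to an $M$-valued holomorphic top form $U$ on $\Omega$, in the sense that $U=u\wedge d\ell_1\wedge\dots\wedge d\ell_c$ along $\ell^{-1}(0)$. Moreover $\|U\|\leq C\|u\|$, where $C$ depends only on $c$ and $\sup|\ell|$.

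\medskip
(\ref{tools.say}.3) Koll\'ar--Nadel vanishing \cite[Thm.D]{FM21}. Assume that $Y$ is projective. If $M$ is a line bundle on $X$ with a semi-positive singular metric $h$ and $A$ is ample on $Y$, then $H^i\bigl(Y,A\otimes f_*(\omega_X\otimes M\otimes\mathcal J(h))\bigr)=0$ for $i>0$.

\medskip
Let $u$ be an $m$-canonical form on $X_y$, where $y\in Y^\circ$ is arbitrary. It extends to the nearby fibers and $\varphi$ is upper semicontinuous, so $|u|^{2/m}\leq V_ue^{\varphi}$ on $X_y$. It follows that
$$
\int_{X_y}|u|^2e^{-(m-1)\varphi}\leq V_u^{m-1}\int_{X_y}|u|^{2/m}=V_u^m.
\eqno{(\ref{tools.say}.4)}
$$
\end{say}

\begin{lem}\label{ext.lem}
Let $P\subset Y$ be a coordinate polydisc and $H\subset P$ an affine linear subspace that meets $Y^\circ$. Let $u$ be a section of $\omega^m_{X/Y}$ on $f^{-1}(H\cap Y^\circ)$ with $\int_HV_u^m<\infty$. Then $u$ extends to a section $s\in H^0\bigl(f^{-1}(P),\omega^m_{X/Y}\bigr)$ such that
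$$
\int_{f^{-1}(P)}|s\wedge dt|^2e^{-(m-1)\varphi}\leq C\int_HV_u^m,
$$
where $C$ depends only on $P$.
\end{lem}

Proof. Choose an affine open set $X^a\subset f^{-1}(Y^\circ)$ that meets $f^{-1}(H)$. Then $\Omega:=X^a\cap f^{-1}(P)$ is Stein. Let $\ell$ be given by orthonormal affine equations of $H$. After multiplying by the Euclidean top form of $H$, we view $u$ as a top form with values in $M:=\omega_{X/Y}^{m-1}$. By (\ref{tools.say}.4), its squared norm for the metric $e^{-(m-1)\varphi}$ is at most $\int_HV_u^m$.

Now (\ref{tools.say}.2) gives $s$ on $\Omega$. Since $\varphi$ is locally bounded from above on $X$, $s$ is locally $L^2$ on $f^{-1}(P)$. So it extends across the analytic set $f^{-1}(P)\setminus\Omega$. \qed

\begin{say}[Local freeness]\label{free.say}
We prove (\ref{main.thm}.1) at a point $y$. Shrink $Y$ so that adapted coordinates centered at $y$ define an \'etale map $t:Y\to\mathbb A^d$. We may enlarge $D$ to $(t_1\cdots t_d=0)$. Indeed, $f$ is smooth over the generic points of the new components, so it remains locally stable in codimension 1. Near $y$ consider the flag
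$$
H_j:=(t_j=t_{j+1}=\dots=t_d),\qquad H_1\subset H_2\subset\dots\subset H_d=Y.
$$
The functions $t_1,\dots,t_j$ are coordinates on $H_j$, and $D$ cuts out on $H_j$ the snc divisor $(t_1\cdots t_j=0)$, as a set.

Multiplying the $t_i$ by general constants replaces the subtori of $\mathbb G_m^d$ that define the $H_j$ by general translates. So we may assume that $T\cap(H_j\setminus D)$ has codimension $\geq 2$ in $H_j$ for every $j$. In particular $H_1\setminus\{y\}\subset Y^\circ$. Thus Definition \ref{mod.defn} and Proposition \ref{hartogs.prop} apply to the restriction of $f$ to each $H_j\cap Y^\circ$.

Let $M_j$ be the module of germs at $y$ of moderate sections over $H_j$. By Proposition \ref{ident.prop}, $M_d$ is the analytic stalk of $f_*\omega^m_{X/Y}$ at $y$. Restriction gives maps $M_{j+1}\to M_j$. We claim that they induce isomorphisms
$$
M_{j+1}/(t_{j+1}-t_j)M_{j+1}\cong M_j.
\eqno{(\ref{free.say}.1)}
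$$
If $u\in M_j$, then $V_u^m$ is integrable near $y$. By Lemma \ref{ext.lem}, $u$ lifts to $M_d$, hence to $M_{j+1}$. This proves surjectivity.

If $s\in M_{j+1}$ restricts to zero, then $s':=s/(t_{j+1}-t_j)$ is holomorphic over $H_{j+1}\cap Y^\circ$. It is moderate at the points of $D\cap H_{j+1}$ that do not lie on $H_j$, and these are dense in $D\cap H_{j+1}$. By Proposition \ref{hartogs.prop}, $s'\in M_{j+1}$. This proves (\ref{free.say}.1).

It follows that $M_1$ is the stalk at $y$ of $(f_*\omega^m_{X/Y})\otimes\OO_{H_1}$. This sheaf has rank $N$ on $H_1\setminus\{y\}$. By its definition, $M_1$ has no $t_1$-torsion, so it is free of rank $N$. By Nakayama's lemma, $M_d$ is generated by $N$ elements. Since it has rank $N$, it is free. \qed
\end{say}

\begin{say}[Norm estimates and pull-backs]
The upper bound in (\ref{main.compl}.1) follows from Propositions \ref{hartogs.prop} and \ref{ident.prop}. For the lower bound, choose polydiscs $y\in P'\Subset P$ such that the $s_i$ form a basis on $P$. The map
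$$
\OO(P)^N\to H^0\bigl(f^{-1}(P),\omega^m_{X/Y}\bigr),\qquad (g_i)\mapsto s=\textstyle\sum g_is_i,
$$
is a continuous bijection of Fr\'echet spaces, hence a homeomorphism. The $L^2$-norm in Lemma \ref{ext.lem} controls the supremum of $s$ on compact sets. Therefore it also controls $\sup_{P'}|g_i|$.

Given $t\in P'\cap Y^\circ$, apply Lemma \ref{ext.lem} to $H=\{t\}$ and $u=\sum c_is_i|_{X_t}$. The extension has $g_i(t)=c_i$, so $|c|^2\leq CV_u^m$ with $C$ independent of $t$ and $c$. This proves Complement \ref{main.compl}.

Next let $\tau$ be as in (\ref{log.cor}.2). A local section of $\omega^m_{X'/Y'}$ over $Y'^\circ$ has the form $\sum g_i\tau^*s_i$, with $g_i$ holomorphic on $Y'^\circ$. For $i\leq k$, the function $t_i\circ\tau$ is a unit times a monomial in the local equations of $D'$. By (\ref{main.compl}.1), the section is moderate iff the $g_i$ grow at most like a power of the logarithm. This holds iff the $g_i$ extend holomorphically. Now (\ref{log.cor}.2) follows from Proposition \ref{ident.prop}. \qed
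\end{say}

\begin{say}[Vanishing and nefness]
Suppose that every local section $s$ of $f_*\omega^m_{X/Y}$ is moderate. Then $V_s^m$ is locally integrable, so (\ref{tools.say}.4) shows that
$$
f_*\Bigl(\omega_X\otimes\omega_{X/Y}^{m-1}\otimes\mathcal J\bigl(e^{-(m-1)\varphi}\bigr)\Bigr)=\omega_Y\otimes f_*\omega^m_{X/Y}.
$$
Thus (\ref{tools.say}.3) gives the vanishing in (\ref{main.thm}.2). By Proposition \ref{ident.prop}, this applies to $f$.

For nefness we use Viehweg's fiber product trick. Set $\FF:=f_*\omega^m_{X/Y}$. Let $f^{(r)}:X^{(r)}\to Y$ be a resolution of the main component of the $r$-fold fiber product that is unchanged over $Y^\circ$ and satisfies Notation \ref{setup}. Since $\FF$ is locally free, \cite[Lem.3.5]{Vie83} says that the K\"unneth isomorphism over $Y^\circ$ extends to an inclusion
$$
f^{(r)}_*\omega^m_{X^{(r)}/Y}\subset\FF^{\otimes r}.
$$
We have $V_{s_1\otimes\dots\otimes s_r}=V_{s_1}\cdots V_{s_r}$, so all local sections of $\FF^{\otimes r}$ are moderate. By Proposition \ref{ident.prop} the inclusion is an equality, and the vanishing above holds for $f^{(r)}$.

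Fix a very ample $A$. By Castelnuovo--Mumford regularity, $\omega_Y\otimes A^{d+1}\otimes\FF^{\otimes r}$ is globally generated for every $r$. Hence $\FF$ is nef. This completes the proof of Theorem \ref{main.thm}. \qed
\end{say}

\begin{say}[Ramified covers]\label{ram.say}
Let $\tau:Y'\to Y$ be as in Corollary \ref{cover.cor}. Localize at a generic point of $\tau^{-1}(D)$ and let $X_1$ be the normalization of $X\times_YY'$ there. By Abhyankar's lemma its special fiber $E_1$ is reduced. The divisor $K_{X_1}+E_1$ is the pull-back of $K_X+E$, so $(X_1,E_1)$ is log canonical by \cite[5.20]{KM98}. Hence any resolution $f':X'\to Y'$ that satisfies Notation \ref{setup} and is unchanged over $\tau^{-1}(Y^\circ)$ is locally stable in codimension 1. The sheaf $f'_*\omega^m_{X'/Y'}$ does not depend on the resolution, so (\ref{cover.cor}.1) follows.

Statement (\ref{log.cor}.1) is local on $Y$. So we can take $Y'$ to be the cover obtained by extracting $e$th roots of $t_1,\dots,t_k$, with Galois group $G=\mu_e^k$. A section is moderate iff its pull-back is. By Proposition \ref{ident.prop},
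$$
\FF_m(f)=\bigl(\tau_*f'_*\omega^m_{X'/Y'}\bigr)^G.
$$
Since $\tau$ is finite and flat, this is a direct summand of a locally free sheaf. \qed
\end{say}

\section{Flatness of minimal models}

\begin{say}[A criterion for local stability]\label{crit.say}
We use the following result of Koll\'ar, Nicaise and Xu \cite[Prop.8]{KNX18}. Let $p:W\to Y$ be a morphism to a smooth variety and let $t_1,\dots,t_d$ be local coordinates centered at $y\in Y$. If the pair $\bigl(W,p^*(t_1\cdots t_d=0)\bigr)$ is log canonical over $\OO_{Y,y}$, then $p$ is flat along $W_y$ and $W_y$ is semi-log-canonical.
\end{say}

\begin{say}[Proof of Theorem \ref{mm.thm}]
Choose $m$ such that $mK_W$ is Cartier and $p$-generated. Since $W$ has canonical singularities, $p_*\OO_W(mK_W)=f_*\omega_X^m$. Fix a point $y\in Y$ and algebraic adapted coordinates centered at $y$.

Let $F$ be a prime divisor over $W$ whose center contains a point $w\in W_y$. Choose a section $S$ of $\OO_W(mK_W)$ over a neighborhood of $y$ that does not vanish at $w$. The discrepancy of $F$ is then $a(F,W)=\frac1m\ord_FS$.

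Write $S=s\otimes f^*(dt)^m$, where $s$ is a local section of $f_*\omega^m_{X/Y}$. By Proposition \ref{ident.prop}, $s$ is moderate. Thus Lemma \ref{order.lem} gives
$$
a(F,W)-\ord_F(t_1\cdots t_d)\geq -1.
$$
So $\bigl(W,p^*(t_1\cdots t_d=0)\bigr)$ is log canonical over $\OO_{Y,y}$, and Paragraph \ref{crit.say} applies. \qed
\end{say}

\begin{say}[Extending families]
It remains to prove (\ref{cover.cor}.2). Let $f':X'\to Y'$ be as in Paragraph \ref{ram.say}. Over $\tau^{-1}(Y^\circ)$ it is its own good minimal model. By \cite[Thm.1.1 and Cor.2.9]{HX13}, $X'$ therefore has a good minimal model over $Y'$, and the $K_{X'}$-MMP over $Y'$ with scaling of an ample divisor ends with such a model $W$.

There are no $K_{X'}$-negative curves in the fibers over $\tau^{-1}(Y^\circ)$, so the MMP is an isomorphism over this open set. The variety $W$ has terminal singularities, and $W\to Y'$ is locally stable by Theorem \ref{mm.thm}. \qed
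\end{say}

\begin{thebibliography}{DLSZ24}

\bibitem[AK00]{AK00} D.~Abramovich and K.~Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. \textbf{139} (2000).

\bibitem[Amb04]{Amb04} F.~Ambro, \emph{Shokurov's boundary property}, J. Differential Geom. \textbf{67} (2004).

\bibitem[BP08]{BP08} B.~Berndtsson and M.~P\u{a}un, \emph{Bergman kernels and the pseudoeffectivity of relative canonical bundles}, Duke Math. J. \textbf{145} (2008).

\bibitem[Dem00]{Dem00} J.-P.~Demailly, \emph{On the Ohsawa--Takegoshi--Manivel $L^2$ extension theorem}, Complex analysis and geometry, Progr. Math., vol.~188, Birkh\"auser, 2000.

\bibitem[dJO97]{dJO97} A.~J.~de~Jong and F.~Oort, \emph{On extending families of curves}, J. Algebraic Geom. \textbf{6} (1997).

\bibitem[DL20]{DL20} S.~Dai and Q.~Li, \emph{On cyclic Higgs bundles}, Math. Ann. \textbf{376} (2020).

\bibitem[DLSZ24]{DLSZ24} Y.~Deng, S.~Lu, R.~Sun and K.~Zuo, \emph{Picard theorems for moduli spaces of polarized varieties}, Math. Ann. \textbf{390} (2024).

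\bibitem[FM21]{FM21} O.~Fujino and S.~Matsumura, \emph{Injectivity theorem for pseudo-effective line bundles and its applications}, Trans. Amer. Math. Soc. Ser. B \textbf{8} (2021).

\bibitem[Fuj78]{Fuj78} T.~Fujita, \emph{On K\"ahler fiber spaces over curves}, J. Math. Soc. Japan \textbf{30} (1978).

\bibitem[Fuj16]{Fuj16} O.~Fujino, \emph{Direct images of relative pluricanonical bundles}, Algebr. Geom. \textbf{3} (2016).

\bibitem[HX13]{HX13} C.~D.~Hacon and C.~Xu, \emph{Existence of log canonical closures}, Invent. Math. \textbf{192} (2013).

\bibitem[Kaw81]{Kaw81} Y.~Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. \textbf{43} (1981).

\bibitem[Kaw82]{Kaw82} Y.~Kawamata, \emph{Kodaira dimension of algebraic fiber spaces over curves}, Invent. Math. \textbf{66} (1982).

\bibitem[Kaw98]{Kaw98} Y.~Kawamata, \emph{Subadjunction of log canonical divisors, II}, Amer. J. Math. \textbf{120} (1998).

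\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.

\bibitem[KNX18]{KNX18} J.~Koll\'ar, J.~Nicaise and C.~Xu, \emph{Semi-stable extensions over 1-dimensional bases}, Acta Math. Sin. (Engl. Ser.) \textbf{34} (2018).

\bibitem[Kol86a]{Kol86a} J.~Koll\'ar, \emph{Higher direct images of dualizing sheaves I}, Ann. of Math. \textbf{123} (1986).

\bibitem[Kol86b]{Kol86b} J.~Koll\'ar, \emph{Higher direct images of dualizing sheaves II}, Ann. of Math. \textbf{124} (1986).

\bibitem[MB85]{MB85} L.~Moret-Bailly, \emph{Un th\'eor\`eme de puret\'e pour les familles de courbes lisses}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{300} (1985).

\bibitem[Nak86]{Nak86} N.~Nakayama, \emph{Hodge filtrations and the higher direct images of canonical sheaves}, Invent. Math. \textbf{85} (1986).

\bibitem[OAI26]{OAI26} OpenAI, \emph{Log abundance in characteristic zero}, preprint, September 2026.

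\bibitem[OT87]{OT87} T.~Ohsawa and K.~Takegoshi, \emph{On the extension of $L^2$ holomorphic functions}, Math. Z. \textbf{195} (1987).

\bibitem[PT18]{PT18} M.~P\u{a}un and S.~Takayama, \emph{Positivity of twisted relative pluricanonical bundles and their direct images}, J. Algebraic Geom. \textbf{27} (2018).

\bibitem[Sch73]{Sch73} W.~Schmid, \emph{Variation of Hodge structure: the singularities of the period mapping}, Invent. Math. \textbf{22} (1973).

\bibitem[Siu02]{Siu02} Y.-T.~Siu, \emph{Extension of twisted pluricanonical sections with plurisubharmonic weight and invariance of semipositively twisted plurigenera for manifolds not necessarily of general type}, Complex geometry (G\"ottingen, 2000), Springer, 2002.

\bibitem[Tak16]{Tak16} S.~Takayama, \emph{Singularities of Narasimhan--Simha type metrics on direct images of relative pluricanonical bundles}, Ann. Inst. Fourier \textbf{66} (2016).

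\bibitem[TY15]{TY15} W.-K.~To and S.-K.~Yeung, \emph{Finsler metrics and Kobayashi hyperbolicity of the moduli spaces of canonically polarized manifolds}, Ann. of Math. \textbf{181} (2015).

\bibitem[Vie83]{Vie83} E.~Viehweg, \emph{Weak positivity and the additivity of the Kodaira dimension for certain fibre spaces}, Algebraic varieties and analytic varieties, Adv. Stud. Pure Math., vol.~1, 1983.

\bibitem[VZ03]{VZ03} E.~Viehweg and K.~Zuo, \emph{On the Brody hyperbolicity of moduli spaces for canonically polarized manifolds}, Duke Math. J. \textbf{118} (2003).

\end{thebibliography}

\end{document}
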